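\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\HH}{{\cal H}}
\newcommand{\KK}{{\cal K}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\Tr}{{\rm Tr}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Cb}{C_{\rm b}}
\newcommand{\QED}{\hspace*{\fill}Q.E.D.\vskip2mm}
\begin{document}

\title{\bf Boundary Entropy and the Infrared Limit\\ of Boundary QFT}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Unitary boundary conditions, not necessarily conformal, are analyzed for an arbitrary compact unitary two-dimensional CFT. At every temperature, the boundary entropy is at least $-12c-\frac12\log Z_2$, where $Z_2$ is a genus two partition function of the bulk theory. Infrared limits of a boundary condition exist along subsequences, and all of them are conformal boundary conditions. This proves the boundary third law and the infrared criticality conjectured by Friedan and Konechny. The conformal boundary conditions of bounded entropy form a compact space.
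\end{abstract}

MSC 2020: 81T40, 81T05, 81T17

\section{Introduction}

We consider a conformal QFT of central charge $c$ on the half-line $x<0$, and ask what an arbitrary boundary at $x=0$ looks like from far away. A conformal boundary reflects energy without delay, so that $T=\bar T$ at $x=0$. A general boundary, such as a magnetic impurity, stores and releases energy, and has scales of its own. If the system is confined to an interval of length $\ell$ with the same boundary at both ends, then
\begin{equation}
\Tr e^{-\beta H_\ell}\sim z(\beta)^2\,e^{\pi c\ell/6\beta}\qquad(\ell\to\infty).\tag{1.1}
\end{equation}
This defines the boundary partition function $z$, and the {\em boundary entropy}
\begin{equation}
s(\beta)=(1-\beta\partial_\beta)\log z(\beta).\tag{1.2}
\end{equation}
For a conformal boundary, $z$ is a constant $g$ and $s=\log g$ \cite{AL}.

Since a bulk term has been subtracted, $s$ need not be positive. E.g., for the critical Ising model in a boundary magnetic field $h$, one has \cite{Ch}
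\begin{equation}
z=\frac{\sqrt\pi\,(\alpha/e)^\alpha}{\Gamma(\alpha+\frac12)},\qquad \alpha\propto h^2\beta .\tag{1.3}
\end{equation}
As the temperature is lowered, $s$ decreases from $0$ to $-\frac12\log2$, and the boundary approaches a conformal one, at which the spin is fixed.

The use of boundary CFT in impurity problems rests on the belief that this behavior is general. Friedan and Konechny showed that $s$ always decreases with $\beta$ \cite{FK1}. Monotonicity, however, does not prevent $s$ from tending to $-\infty$, nor the boundary from running away without approaching a fixed point. In \cite{FK2} they conjectured that
\begin{center}
(a) the boundary entropy is bounded below (``third law''),\\
(b) every boundary becomes critical in the infrared.
\end{center}
We shall prove (a) and (b) for every compact unitary bulk theory. Rationality is not needed. About the boundary we assume, apart from regularity, only that the correlation functions of bulk fields on a finite cylinder can be computed both from a boundary state and as thermal traces on a Hilbert space. This is Cardy's condition \cite{C} with field insertions. The hypotheses are stated in Sect.\ 2, and the results are as follows.

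In Sect.\ 3, we show that the normalized boundary states of {\em all} boundary conditions, at {\em all} temperatures, obey a bound which depends only on the bulk (Thm.\ 3.2). Reflection positivity estimates the sum of the squared one-point functions by the amplitude of a disc with a handle. The latter is estimated by the boundary state itself, but with half the exponent and at a larger radius. A lower bound on the Casimir pressure compares the two radii, and so closes the inequality.

In Sect.\ 4, we deduce the third law in the explicit form (Thm.\ 4.3)
\begin{equation}
s(\beta)\ \geq\ -12c-\tfrac12\log Z_2 .\tag{1.4}
\end{equation}
Here $Z_2$ is the partition function of the bulk on one fixed surface of genus two. Some dependence on the bulk beyond $c$ is unavoidable: the Dirichlet condition of a free boson of radius $R$ has $s={\rm const}-\frac12\log R$.

In Sect.\ 5, we show that every sequence of scales tending to infinity has a subsequence along which the boundary state, all correlation functions on the strip, and the spectrum of the strip Hamiltonian converge. Each limit satisfies $T=\bar T$ and Cardy's condition, and has $g=e^{s(\infty)}$ (Thm.\ 5.3). The limits form a compact connected set. This is the sense in which we prove (b); we do not exclude a drift, of vanishing speed, along a continuous family of fixed points. We also show that the conformal boundary conditions with $g\leq G$ form a compact space (Thm.\ 5.4).

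Let us compare this with earlier work. Longo and Rehren \cite{LR} described the conformal boundaries which preserve a completely rational chiral algebra in terms of its non-local extensions, and found finitely many irreducible ones. Once the preserved symmetry is only the Virasoro algebra, continuous families occur, and Thm.\ 5.4 is a substitute for finiteness. Boundary QFT's which are covariant only under time translations were constructed by Longo and Witten \cite{LW}. We work with the partition functions and boundary states considered in \cite[Sect.\ 7]{LR}, rather than with nets of algebras.

Lower bounds on the entropy were known for conformal boundaries under restrictions on the bulk. For $c<1$ they follow from the classification. Friedan, Konechny and Schmidt-Colinet \cite{FKS} obtained a bound for $c\geq1$, provided the lowest nonzero bulk dimension exceeds $(c-1)/12$. They also showed that their method, which uses only the cylinder partition function, cannot remove this restriction. Further bootstrap bounds are given in \cite{FKS2,CMW,MR}. For diagonal rational theories, Gannon and Rayhaun \cite[Claim 3.14]{GR} argue that the identity Cardy state has the least $g$. In these cases the constants are much better than ours. As far as we know, (1.4) is the first bound for a general bulk, even for conformal boundaries, and the first general bound for non-conformal ones. Concerning (b), it was shown in \cite{FK2}, under an assumption of asymptotic conformal invariance, that the two-point function of the boundary energy vanishes in the infrared. The existence of a limiting theory was left open there.

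The monotonicity of $s$ is not new (see also \cite{CST} for an entropic version). We derive it again from our hypotheses, using the kernel $1-\cos\varphi$ of \cite{FK1}, because Sect.\ 5 requires the identity behind it.

\section{Boundary conditions for a compact CFT}

{\bf 2.1. The bulk.}
\vskip2mm
We list the properties of the bulk theory which will be used. They belong to the genus zero part of Segal's axioms \cite{S}. Inner products are linear in the second entry.

{\bf 2.1 Definition:} A {\em compact unitary CFT} consists of the following data.

(i) A Hilbert space $\HH$ carries two commuting unitary positive-energy representations $L_n,\bar L_n$ of the Virasoro algebra, both of central charge $c>0$. Put $D=L_0+\bar L_0$ and $S=L_0-\bar L_0$. The operator $q^D$ is trace class for $0<q<1$, the spectrum of $S$ lies in $\ZZ$, and $\ker D$ is spanned by a unit vector $\Omega$. An anti-unitary involution $\Theta$ fixes $\Omega$ and commutes with all $L_n,\bar L_n$. We denote by $V$ the span of the eigenvectors of $D$, and by $\Delta_1>0$ its least nonzero eigenvalue.

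(ii) There are fields $Y(v,\zeta)$, linear in $v\in V$ and covariant under dilations and rotations. For distinct points with $r<|\zeta_j|<1$, the radially ordered products extend to bounded operators $Y(v_1,\zeta_1)\cdots Y(v_n,\zeta_n)\,r^D$, which are symmetric in the fields and real analytic in the points. One has $Y(\Omega,\zeta)=1$ and $Y(v,\zeta)\Omega=e^{\zeta L_{-1}+\bar\zeta\bar L_{-1}}v$. With $\nu=L_{-2}\Omega$, the Ward identities
\begin{gather*}
Y(\nu,\zeta)=\sum_nL_n\zeta^{-n-2},\qquad \partial_\zeta Y(v,\zeta)=Y(L_{-1}v,\zeta),\\
Y(\nu,\zeta)Y(v,\zeta')=\sum_n(\zeta-\zeta')^{-n-2}\,Y(L_nv,\zeta')\qquad(\zeta\hbox{ near }\zeta')
\end{gather*}
hold, along with their anti-holomorphic counterparts for $\bar\nu=\bar L_{-2}\Omega$.

(iii) If the closed discs with centers $\zeta_1,\zeta_2$ and radii $r_1,r_2$ are disjoint and lie in the open unit disc, then $v_1\otimes v_2\mapsto Y(r_1^Dv_1,\zeta_1)Y(r_2^Dv_2,\zeta_2)\Omega$ extends to a bounded map $\HH\otimes\HH\to\HH$.
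\vskip2mm

Let $e_j$ be an orthonormal basis of eigenvectors of $D$, and put
\begin{equation}
\eta:=\sum_jY\big((\tfrac38)^D\Theta e_j,-\tfrac i2\big)\,Y\big((\tfrac38)^De_j,\tfrac i2\big)\,\Omega,\qquad Z_2:=\|\eta\|^2.\tag{2.1}
\end{equation}
The sum converges in $\HH$ by (iii) with $r_1=r_2=\frac9{20}$, because $\sum_j(\frac56)^D\Theta e_j\otimes(\frac56)^De_j$ converges in $\HH\otimes\HH$. The vector $\eta$ is the amplitude of a disc with a handle. Thus $Z_2$ is the genus two partition function of its double, in the normalization given by sewing round discs.

Fields on the cylinder $u=\xi+i\varphi\in\CC/2\pi i\ZZ$ are defined as usual by
$$v(u):=Y(e^{\xi D+i\varphi S}Rv,\,e^u).$$
Here $R$ is the invertible operator on $V$, commuting with $\Theta$, which implements the change of coordinate $u\mapsto e^u-1$ in both Virasoro algebras \cite{Z}, \cite[Chap.\ 6]{FB}. Conjugation by $e^{\xi D+i\varphi S}$ translates these fields by $\xi+i\varphi$. With $T(u):=\nu(u)$, the Ward identities become
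\begin{gather}
T(u)=\sum_nL_ne^{-nu}-\frac c{24},\qquad \partial_uv(u)=(L_{-1}v)(u),\notag\\
T(u)v(u')=\sum_n(u-u')^{-n-2}(L_nv)(u'),\tag{2.2}
\end{gather}
and similarly for $\bar T(u):=\bar\nu(u)$. The reflection $\theta$ takes $v(u)$ to $(\Theta v)(\bar u)$, or equivalently $Y(v,\zeta)$ to $Y(\Theta v,\bar\zeta)$.

\vskip3mm
{\bf 2.2. The boundary.}
\vskip2mm
Let $\HH^\times$ be the space of formal sums $B$ of eigenvectors of $D$ such that $r^DB\in\HH$ for all $0<r<1$. It is a Fr\'echet space with the norms $\|r^DB\|$. Its bounded subsets are relatively compact, because $q^D$ is compact. If $X$ is a product of cylinder fields at distinct points with $-\lambda<\xi<0$, then $\la B,Xe^{-\lambda D}B'\ra$ is well defined and jointly continuous in $B,B'\in\HH^\times$, by Def.\ 2.1(ii).

On the Euclidean strip $w=x+i\tau$, $-\ell<x<0$, a {\em configuration} is a formal product $X=v_1[w_1]\cdots v_n[w_n]$ at distinct points. It has {\em height} $t$ if $0<\tau_j<t$ for all $j$. We write $X^{+t}$ for its translate by $it$, and $\theta v[w]:=(\Theta v)[\bar w]$. At inverse temperature $\beta$ we always put
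\begin{equation}
\kappa=2\pi/\beta,\qquad \lambda=\kappa\ell,\qquad X_\beta=\prod_j(\kappa^Dv_j)(\kappa w_j).\tag{2.3}
\end{equation}

{\bf 2.2 Definition:} A {\em boundary condition} is a family $B_\beta\in\HH^\times$, $\beta>0$, with the following two properties.

(i) The map $\beta\mapsto B_\beta$ is $C^2$, $SB_\beta=0$, and $z(\beta):=\la\Omega,B_\beta\ra>0$.

(ii) For every $\ell>0$ there are a Hilbert space $\KK_\ell$, a self-adjoint operator $H_\ell$ on it with $\Tr e^{-tH_\ell}<\infty$ for $t>0$, and bounded operators $\Phi_t(X)$ for the configurations $X$ of height $t$, such that
\begin{gather}
\Phi_t(1)=e^{-tH_\ell},\qquad \Phi_t(X)^*=\Phi_t((\theta X)^{+t}),\notag\\
\Phi_t(X)\Phi_{t'}(X')=\Phi_{t+t'}(X^{+t'}X'),\tag{2.4}\\
\Tr\Phi_\beta(X)=e^{\lambda c/12}\,\la B_\beta,\,X_\beta\,e^{-\lambda D}B_\beta\ra .\tag{2.5}
\end{gather}
It is {\em conformal} if $B_\beta=B$ is independent of $\beta$ and $(L_n-\bar L_{-n})B=0$ for all $n$.
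\vskip2mm

{\it Comments:} 1. $\Phi_t(X)$ is the Euclidean evolution along the strip with the fields $X$ inserted. It is trace class because, for small $\delta>0$,
\begin{equation}
\Phi_t(X)=e^{-\delta H_\ell}\,\Phi_{t-2\delta}(X^{-\delta})\,e^{-\delta H_\ell}.\tag{2.6}
\end{equation}

2. These properties express that the boundary is unitary and local, and that it admits the two quantizations on which the definition of $s$ in \cite{AL,FK2} is based. They are our hypotheses, and we shall not construct models here. We assume no ultraviolet fixed point, no space of couplings, and no operators localized at the boundary.

3. For $\mu>0$ and $E\in\RR$, the {\em rescaled} family
\begin{equation}
B^{(\mu)}_\beta:=e^{E\mu\beta}B_{\mu\beta}\tag{2.7}
\end{equation}
is again a boundary condition. Its Hamiltonian is $\mu(H_{\mu\ell}-2E)$, and its evolution operators are $e^{2E\mu t}\Phi_{\mu t}(\prod_j(\mu^Dv_j)[\mu w_j])$. This is the renormalization group; $E$ shifts the zero of the boundary energy.

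\vskip3mm
{\bf 2.3. Reflection positivity.}
\vskip2mm
Fix a boundary condition, and let $b=b_\beta:=B_\beta/z(\beta)$. For products $X$ of cylinder fields, put
$$N(\lambda):=\la b,e^{-\lambda D}b\ra,\qquad \la X\ra:=\frac{\la b,Xe^{-\lambda D}b\ra}{N(\lambda)},\qquad \omega(X):=\la b,X\Omega\ra=\lim_{\lambda\to\infty}\la X\ra .$$
These functionals are invariant under translations of $\varphi$. We write $\la X;X'\ra=\la XX'\ra-\la X\ra\la X'\ra$. The function $N\geq1$ is decreasing, and
\begin{equation}
Z(\beta,\ell):=\Tr e^{-\beta H_\ell}=z(\beta)^2\,e^{\lambda c/12}\,N(\lambda).\tag{2.8}
\end{equation}
This gives (1.1), and we define $s$ by (1.2).

{\bf 2.3 Lemma:} Fix $\beta$ and $\ell$. There is a Hilbert space containing a vector $U$, and vectors $[X]$ for all products $X$ of cylinder fields in the region $-\lambda<\xi<0$, $0<\varphi<\pi$, such that
\begin{gather}
\la[X],[X']\ra=\la\theta X\cdot X'\ra,\tag{2.9}\\
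\|U_c\|^2=\beta^2\partial_\beta^2\log Z(\beta,\ell),\qquad \la[X]_c,U_c\ra=-\beta\partial_\beta\la\theta X\ra .\tag{2.10}
\end{gather}
The subscript $c$ denotes the component orthogonal to the unit vector $[1]$. In the last derivative, $\ell$ and the strip configuration representing $\theta X$ via (2.3) are held fixed.

{\it Proof:} Represent $X$ by a configuration of height $\beta/2$. In the space of Hilbert-Schmidt operators on $\KK_\ell$, put $[X]=Z^{-1/2}\Phi_{\beta/2}(X)$ and $U=Z^{-1/2}\beta H_\ell e^{-\beta H_\ell/2}$. Then (2.9) follows from (2.4), (2.5) and periodicity. For (2.10), differentiate the traces of $e^{-\beta'H_\ell}$ and of $e^{-(\beta'-\beta/2)H_\ell}\Phi_{\beta/2}(X)^*$ at $\beta'=\beta$. \QED

By (2.9), $[X]$ depends continuously on the points, so it may be integrated over them. The Cauchy-Schwarz inequality gives in the limit $\ell\to\infty$
\begin{equation}
|\omega(X)|^2\leq\omega(\theta X\cdot X)\tag{2.11}
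\end{equation}
whenever $X$ is localized in the upper half of the unit disc.

\section{A uniform bound on boundary states}

Throughout this section $\beta$ is fixed, and $\lambda$ varies with $\ell$.

\vskip3mm
{\bf 3.1. The Casimir pressure.}
\vskip2mm
The first lemma is a thermal version of the quantum energy inequalities of \cite{Fl,FH}. Its proof uses the passivity of equilibrium states \cite{PW} in Euclidean form.

{\bf 3.1 Lemma:} For $0<\lambda<\lambda'$,
\begin{equation}
N(\lambda)\leq N(\lambda')\exp\frac c{12}\Big(\lambda'-\lambda+\frac{4\pi^2}\lambda-\frac{4\pi^2}{\lambda'}\Big).\tag{3.1}
\end{equation}

{\it Proof:} Because $Sb=0$, the expectation $\la T(u)\ra$ is the constant $m=\frac12(\la D\ra-\frac c{12})$. By holomorphy and rotation invariance, $\la T(u)T(u')\ra=\Gamma(u-u')$ depends only on the difference. The function $\Gamma(w)$ is even, $2\pi i$-periodic, and holomorphic for $|{\rm Re}\,w|<\lambda$ outside $2\pi i\ZZ$. By (2.2), its principal part at $0$ is $\frac c2w^{-4}+2mw^{-2}$. For real $f\in C_c^\infty(-\lambda,0)$, put
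$$F(\varphi)=\iint f(\xi)f(\xi')\,\Gamma(\xi-\xi'+i\varphi)\,d\xi\,d\xi'\qquad(0<\varphi<2\pi).$$
By (2.9), $F(\sigma+\sigma')$ is the inner product of the vectors $\int f(\xi)[T(\xi+i\sigma)]d\xi$ for $\sigma$ and $\sigma'$. Hence $F\geq0$ and $F(\sigma+\sigma')\leq\frac12(F(2\sigma)+F(2\sigma'))$, so $F$ is convex. It also satisfies $F(2\pi-\varphi)=F(\varphi)$. Therefore $F'\leq0$ on $(0,\pi)$.

The regular part of $\Gamma$ contributes to $F$ a function which is smooth and even near $\varphi=0$, so it does not affect $F'(0+)$. For ${\rm Im}\,w>0$, the principal part equals $\int_0^\infty(\frac c{12}p^3-2mp)e^{ipw}dp$. With $\hat f(p)=\int f(\xi)e^{ip\xi}d\xi$ we get
$$0\leq-F'(0+)=\int_0^\infty\big(\tfrac c{12}p^4-2mp^2\big)|\hat f(p)|^2dp=\pi\int\big(\tfrac c{12}f''^{\,2}-2mf'^{\,2}\big)d\xi .$$
This extends to the closure of $C_c^\infty(-\lambda,0)$ in the Sobolev space $H^2$, which contains $f=1-\cos(2\pi\xi/\lambda)$. Thus $2m\leq\frac c{12}(2\pi/\lambda)^2$, that is,
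$$-\partial_\lambda\log N=\la D\ra\leq\frac c{12}\Big(1+\frac{4\pi^2}{\lambda^2}\Big).$$
Integration gives (3.1). \QED

\vskip3mm
{\bf 3.2. Inserting a handle.}
\vskip2mm
{\bf 3.2 Theorem:} For every boundary condition and all $\beta,\lambda>0$,
\begin{equation}
\la b_\beta,e^{-\lambda D}b_\beta\ra\ \leq\ Z_2\,\exp\Big(23.3\,c+\frac{\pi^2c}{3\lambda}\Big).\tag{3.2}
\end{equation}
For $\lambda\geq2\log16$, the term $\pi^2c/3\lambda$ may be omitted. In particular, all normalized boundary states lie in one compact subset of $\HH^\times$.

{\it Proof:} Put $M(r)=\|r^Db\|$, so that $M(r)^2=N(2\log\frac1r)$. For $y\in\CC$ and $\rho>0$ with $|y|+\rho<1$, let
$$W(y,\rho)=e^{iy(L_{-1}-\bar L_{-1})}\rho^D,\qquad \Psi(y,\rho):\ v\mapsto\la b,W(y,\rho)v\ra .$$
One has $W(y,\rho)=W(y_0,\rho_0)\,W(\frac{y-y_0}{\rho_0},\frac\rho{\rho_0})$. By Lemma A.1(i), the last factor is a contraction if $|y-y_0|+\rho\leq\rho_0$. Hence the norms of the linear functionals $\Psi$ satisfy
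\begin{equation}
\|\Psi(y,\rho)\|\leq\|\Psi(y_0,\rho_0)\|\qquad\hbox{if}\quad|y-y_0|+\rho\leq\rho_0,\tag{3.3}
\end{equation}
and $\|\Psi(0,r)\|=M(r)$.

For real $y$ we have $W(y,\rho)v=Y(\rho^Dv,iy)\Omega$. Let $X_j=Y((\frac3{16})^De_j,\frac i4)$. By dilation covariance, $\sum_j\theta X_j\cdot X_j\,\Omega=2^{-D}\eta$. So (2.11) yields
\begin{align}
\|\Psi(\tfrac14,\tfrac3{16})\|^2=\sum_j|\omega(X_j)|^2&\leq\sum_j\omega(\theta X_j\cdot X_j)\notag\\
&=\la b,2^{-D}\eta\ra\leq M(\tfrac12)\,\|\eta\| .\tag{3.4}
\end{align}
The left side is quadratic in $b$, while the right side is linear.

We now move this estimate to the center of the disc. For $v\in V$, the function $y\mapsto\Psi(y,\frac1{16})v$ is holomorphic in $|y|<\frac{15}{16}$. By (3.3), its modulus is at most $\|\Psi(\frac14,\frac3{16})\|\,\|v\|$ for $|y-\frac14|\leq\frac18$, and at most $M(\frac{13}{16})\|v\|$ for $|y-\frac14|\leq\frac12$. The point $y=0$ lies on the circle about $\frac14$ whose radius is the geometric mean of $\frac18$ and $\frac12$. Hadamard's three circles theorem gives
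$$M(\tfrac1{16})^2\leq\|\Psi(\tfrac14,\tfrac3{16})\|\;M(\tfrac{13}{16}).$$
Combining this with (3.4) and $M(\frac12)\leq M(\frac{13}{16})$, we find
\begin{equation}
N(\lambda_2)^4\leq Z_2\,N(\lambda_1)^3,\qquad\lambda_1=2\log\tfrac{16}{13},\quad\lambda_2=2\log16 .\tag{3.5}
\end{equation}
For these two values, (3.1) gives $N(\lambda_1)\leq e^{7.76c}N(\lambda_2)$. Since $N(\lambda_2)$ is finite, it follows that $N(\lambda_2)\leq e^{23.3c}Z_2$. The same bound holds for $\lambda\geq\lambda_2$ by monotonicity. For $\lambda<\lambda_2$, apply (3.1) once more and use $\lambda_2<2\pi$. \QED

\section{The third law}

{\bf 4.1. The energy of a boundary layer.}
\vskip2mm
The specific heat of the boundary is
\begin{equation}
\Cb(\beta):=-\beta s'(\beta)=\beta^2(\log z)''(\beta).\tag{4.1}
\end{equation}
We shall express it through the fluctuations of the energy near the boundary. This energy is defined as the total energy minus the energy in the interior.

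Fix $0<\eps<1$ and a smooth function $\chi:[0,\infty)\to[0,1]$ which vanishes on $[0,\eps/2]$ and equals $1$ on $[\eps,\infty)$. For $\lambda>3$, let $f(\xi)=\chi(-\xi)\chi(\lambda+\xi)$ on $[-\lambda,0]$. Put $Q=T+\bar T$, and, in the Hilbert space of Lemma 2.3,
\begin{equation}
a(\sigma):=U_c+\int f(\xi)\,[Q(\xi+i\sigma)]_c\,d\xi\qquad(0<\sigma<\pi).\tag{4.2}
\end{equation}
The energy density on the strip is $-\kappa^2Q/2\pi$. So $a(\sigma)$ represents $\beta$ times the energy of the two boundary layers. Only the definition (4.2) enters the proofs.

{\bf 4.1 Proposition:} For fixed $\beta$ and $\chi$,
\begin{equation}
\lim_{\ell\to\infty}\frac1{2\pi}\int_0^{2\pi}(1-\cos\varphi)\,\|a(\varphi/2)\|^2\,d\varphi=2\Cb(\beta)+\frac c3\int_0^\infty(1-\chi)^2 .\tag{4.3}
\end{equation}

{\it Proof:} The square of (4.2) has three terms. Since $b-\Omega$ is orthogonal to $\Omega$ and $C^2$ in $\beta$, the quantities $\log N(\lambda)$ and $\la D\ra$, as well as their first two $\beta$-derivatives at fixed $\ell$, are $O(\lambda^2e^{-\Delta_1\lambda})$. By (2.8) and (2.10),
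\begin{equation}
\|U_c\|^2=2\Cb(\beta)+\frac{c\lambda}6+o(1).\tag{4.4}
\end{equation}
The strip field $(\nu+\bar\nu)[w]$ has the expectation $\kappa^2(\la D\ra-\frac c{12})$. Hence
\begin{equation}
\la[Q(u)]_c,U_c\ra=-\kappa^{-2}\beta\partial_\beta\big(\kappa^2(\la D\ra-\tfrac c{12})\big)=-\frac c6+O(\lambda^2e^{-\Delta_1\lambda}),\tag{4.5}
\end{equation}
independently of $u$.

The third term is $\iint f(\xi)f(\xi')\,G\,d\xi\,d\xi'$ with $G=\la Q(\xi+i\varphi);Q(\xi')\ra$. We compare $G$ with its vacuum value $G_0=\gamma(w)+\gamma(\bar w)$, where $w=\xi-\xi'+i\varphi$ and $\gamma(w)=\frac c2(2\sinh\frac w2)^{-4}$. One has
\begin{align}
\gamma(w)&=\frac c{12}\sum_{n\geq2}(n^3-n)e^{-nw}&&({\rm Re}\,w>0),\tag{4.6}\\
\gamma(w)&=\frac c{12}\int_\RR\frac{(p^3+p)\,e^{ipw}}{1-e^{-2\pi p}}\,dp&&(0<{\rm Im}\,w<2\pi),\tag{4.7}
\end{align}
the second formula reducing to the first by residues. Now
$$\int_0^{2\pi}(1-\cos\varphi)\,e^{-p\varphi}d\varphi=\frac{1-e^{-2\pi p}}{p^3+p}.$$
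So by (4.7) and Plancherel's formula, $G_0$ contributes exactly $\frac c6\int f^2$ to the left side of (4.3).

It remains to show that the contribution of $G-G_0$ tends to zero. By (2.2), this function is $O(|w|^{-2})$ at coinciding points. Thus $(1-\cos\varphi)(G-G_0)$ is bounded on the domain of integration, and we may integrate over $\varphi$ first, at $\xi\neq\xi'$. This selects the Fourier modes $n=0,\pm1$, which vanish for $G_0$ by (4.6). The zero mode of $G$ is $\la D^2\ra-\la D\ra^2=O(e^{-\Delta_1\lambda})$. For $\xi>\xi'$, the modes $n=\pm1$ of $G$ are
$$N(\lambda)^{-1}\,\la Q_ne^{\xi D}b,\ e^{-(\xi-\xi')D}\,Q_ne^{-(\lambda+\xi')D}b\ra,\qquad Q_n=L_n+\bar L_{-n},$$
and for $\xi<\xi'$ the two points are exchanged. The operators $Q_{\pm1}=Q_{\mp1}^*$ annihilate $\Omega$. Therefore $Q_{\pm1}e^{-tD}b$ is orthogonal to $\Omega$, and by (A.1) its norm is $O(e^{-\Delta_1t})$ for $t\geq\eps/2$. The three exponents add up to $\lambda$, so these modes are $O(e^{-\Delta_1\lambda})$, uniformly on the support of $f\otimes f$. The contribution of $G-G_0$ is thus $O(\lambda^2e^{-\Delta_1\lambda})$.

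Adding up, we obtain
$$2\Cb+\frac c6\Big(\lambda-2\int f+\int f^2\Big)+o(1)=2\Cb+\frac c6\int_{-\lambda}^0(1-f)^2+o(1),$$
which is (4.3). \QED

The last term in (4.3) is at most $c\eps/3$. Letting $\eps\to0$, we recover the theorem of Friedan and Konechny.

{\bf 4.2 Corollary \cite{FK1}:} $\Cb\geq0$. Thus $\log z$ is convex and $s$ is non-increasing.

\vskip3mm
{\bf 4.2. The lower bound.}
\vskip2mm
{\bf 4.3 Theorem:} For every boundary condition of a compact unitary CFT and every $\beta>0$,
\begin{equation}
s(\beta)\geq-12c-\tfrac12\log Z_2 .\tag{4.8}
\end{equation}
The limits $g:=\lim_{\beta\to\infty}e^{s(\beta)}>0$ and $E:=-\lim_{\beta\to\infty}(\log z)'(\beta)\in\RR$ exist, and
\begin{equation}
g\leq e^{E\beta}z(\beta)\leq e^{s(\beta)} .\tag{4.9}
\end{equation}

{\it Proof:} For a positive operator $A$ and an integer $n\geq1$ one has $\Tr A^n\leq(\Tr A)^n$. Together with (2.8) and $N\geq1$, this gives
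$$z(n\beta)^2\leq Z(n\beta,\ell)\leq Z(\beta,\ell)^n .$$
By convexity, $\log z(n\beta)\geq\log z(\beta)+(n-1)\beta(\log z)'(\beta)$. Take logarithms, divide by $n$ and let $n\to\infty$:
$$2\beta(\log z)'(\beta)\leq\log Z(\beta,\ell)=2\log z(\beta)+\frac{\lambda c}{12}+\log N(\lambda).$$
Hence $2s(\beta)\geq-\lambda c/12-\log N(\lambda)$ for every $\lambda$. Choose $\lambda=2\log16$, so that $\lambda/12<0.5$. Then Thm.\ 3.2 gives (4.8).

Being monotone and bounded below, $s$ converges to some $\log g$. From $(\log z)''=-s'/\beta$ we get
$$0\leq\int_\beta^\infty(\log z)''\leq\frac{s(\beta)-\log g}\beta .$$
So $E$ exists, and $\log g-s(\beta)\leq\beta\big((\log z)'(\beta)+E\big)\leq0$. Adding $s(\beta)$ gives (4.9). \QED

\section{The infrared limit}

{\bf 5.1. The specific heat controls the flow.}
\vskip2mm
By Thm.\ 4.3, the integral $\int_1^\infty\Cb(\beta)\,d\beta/\beta$ is finite. We show next that $\Cb$ dominates both the velocity $\dot b:=\beta\partial_\beta b_\beta$ of the flow and the failure of the condition $T=\bar T$.

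{\bf 5.1 Proposition:} Let $v\in V$ and $X=v(-1)$, and put
\begin{equation}
\alpha_\beta(\varphi):=\la\dot b,X\Omega\ra+\sum_{n\neq0}\frac{e^{-in\varphi}}n\,\la b,(L_n-\bar L_{-n})X\Omega\ra .\tag{5.1}
\end{equation}
There is a constant $K_v$, depending only on $v$ and the bulk, such that
\begin{equation}
\int_{3\pi/4}^{5\pi/4}|\alpha_\beta(\varphi)|^2\,d\varphi\leq K_v\,\Cb(\beta).\tag{5.2}
\end{equation}

{\it Proof:} The series (5.1) converges exponentially by Lemma A.1(ii). Let $X'=(\Theta v)(-1+i\frac\pi2)$, so that $\theta X'$ is a rotation of $X$. For $\varphi\in[\frac{3\pi}4,\frac{5\pi}4]$, Lemma 2.3 gives
\begin{equation}
\la[X']_c,a(\varphi-\tfrac\pi2)\ra=-\beta\partial_\beta\la X\ra+\int f(\xi)\,\la Q(\xi+i\varphi);X\ra\,d\xi .\tag{5.3}
\end{equation}
We claim that (5.3) tends to $-\alpha_\beta(\varphi)$ when first $\ell\to\infty$ and then $\eps\to0$. This suffices. Indeed, $1-\cos\varphi\geq1$ on $[\frac\pi2,\frac{3\pi}2]$, so by the Cauchy-Schwarz inequality the integral of the squared modulus of (5.3) is at most
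$$\la\theta X'\cdot X'\ra\cdot\frac12\int_0^{2\pi}(1-\cos\varphi)\|a(\varphi/2)\|^2d\varphi .$$
By Prop.\ 4.1 and Fatou's lemma, the left side of (5.2) is then at most $2\pi\,\omega(\theta X'\cdot X')\,\Cb(\beta)$. The factor $\omega(\theta X'\cdot X')$ is bounded in terms of $v$ and the bulk by Thm.\ 3.2.

To prove the claim, consider first the derivative in (5.3). By (2.3), it acts on $b$, on $\lambda$, and on the factors $\kappa$ in the field and in its position. The terms involving the far boundary are $O(\lambda e^{-\Delta_1\lambda})$. Since $-\beta\partial_\beta=\kappa\partial_\kappa$, the limit for $\ell\to\infty$ is
\begin{equation}
-\la\dot b,X\Omega\ra+d+\tilde d,\tag{5.4}
\end{equation}
where $d=\omega\big((L_0v-L_{-1}v)(-1)\big)$ and $\tilde d=\omega\big((\bar L_0v-\bar L_{-1}v)(-1)\big)$.

Next, we may pass to the limit under the integral in (5.3). For $-\lambda+\frac\eps2\leq\xi\leq-3$, write
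$$Q(\xi+i\varphi)e^{-\lambda D}b=e^{(\xi+1)D}\psi,\qquad\psi=Q(-1+i\varphi)\,e^{-(\lambda+\xi+1)D}b .$$
The norm of $\psi$ is bounded independently of $\xi$ and $\lambda$, and $\la\Omega,\psi\ra=-\frac c{12}$ because $Sb=0$. Hence $\la Q(\xi+i\varphi)X\ra=-\frac c{12}\omega(X)+O(e^{\Delta_1\xi})$. The product $\la Q\ra\la X\ra$ has the same leading term, so the integrand is $O(e^{\Delta_1\xi})$, uniformly in $\lambda$. On $[-3,-\frac\eps2]$ the convergence is uniform. The limit of the integrand is $\chi(-\xi)(p+\tilde p)(\xi+i\varphi)$, where
$$p(u)=\omega\big((T(u)+\tfrac c{24})X\big),\qquad\tilde p(u)=\omega\big((\bar T(u)+\tfrac c{24})X\big).$$

The function $p$ is $2\pi i$-periodic, holomorphic for $\xi<0$ except for the pole at $u=-1$, and $O(e^{2\xi})$ as $\xi\to-\infty$. For $\xi>-1$ it equals $\sum_np_ne^{-nu}$ with $p_n=\la b,L_nX\Omega\ra$. By Lemma A.1(ii), this series continues $p$ across the line $\xi=0$. The same applies to the complex conjugate of $\tilde p$, with $\tilde p_n=\la b,\bar L_nX\Omega\ra$. So we may let $\eps\to0$, and we have to compute $I=\int_{-\infty}^0p(\xi+i\varphi)\,d\xi$ and its analogue $\tilde I$.

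Integrate $u\,p(u)$ around the half-strip $\xi\leq0$, $\varphi-2\pi\leq{\rm Im}\,u\leq\varphi$. By (2.2), the residue at $u=-1$ is $d$. The two horizontal sides together give $-2\pi iI$. Therefore
$$-2\pi iI-\int_{\varphi-2\pi}^\varphi t\,p(it)\,dt=2\pi i\,d .$$
Inserting the series, and treating $\tilde p$ by complex conjugation, we obtain
\begin{align*}
I&=-d-\sum_{n\neq0}\frac{p_n}ne^{-in\varphi}+ip_0(\varphi-\pi),\\
\tilde I&=-\tilde d-\sum_{n\neq0}\frac{\tilde p_n}ne^{in\varphi}-i\tilde p_0(\varphi-\pi).
\end{align*}
Here $p_0=\tilde p_0$ because $Sb=0$. The sum of $I$, $\tilde I$ and (5.4) is $-\alpha_\beta(\varphi)$, as claimed. \QED

\vskip3mm
{\bf 5.2. Limits of boundary conditions.}
\vskip2mm
{\bf 5.2 Lemma:} Let $B^k$ be a sequence of boundary conditions. Suppose that for every $\beta$, $B^k_\beta$ converges to the same $B\in\HH^\times$, and that $\la\Omega,B\ra>0$. Then the constant family $B$ is a boundary condition. All traces (2.5) converge, and the $j$-th eigenvalue of $H^k_\ell$ converges to the $j$-th eigenvalue of $H_\ell$.

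{\it Proof:} Def.\ 2.2(i) is clear, and the right side of (2.5) converges by continuity. Fix $\ell$, and let $E^k_1\leq E^k_2\leq\dots$ be the eigenvalues of $H^k_\ell$, continued by $+\infty$ if they are finite in number. By means of eigenbases, we regard all $\KK^k_\ell$ as subspaces of $\ell^2({\mathbb N})$. Since $j\,e^{-tE^k_j/2}\leq Z^k(t/2,\ell)$ is bounded in $k$, we have $e^{-tE^k_j}\leq{\rm const}/j^2$ for each $t>0$.

Along a free ultrafilter, $E^k_j\to E_j\in(-\infty,\infty]$. Let $\KK_\ell$ be spanned by the basis vectors with $E_j<\infty$, and let $H_\ell$ be diagonal with eigenvalues $E_j$. By the bound just obtained, $e^{-tH^k_\ell}\to e^{-tH_\ell}$ in trace norm, where these operators are extended by zero.

The square of the Hilbert-Schmidt norm of $\Phi^k_t(X)$ is one of the traces (2.5), with $\beta=2t$. It is therefore bounded in $k$, and $\Phi^k_t(X)$ has a weak limit $\Phi_t(X)$ along the ultrafilter. By (2.6), the convergence holds in trace norm, and the limit is supported on $\KK_\ell$. Hence (2.4) and (2.5) pass to the limit. Finally, the $E_j$ are determined by the function $\lim_kZ^k(\beta,\ell)$. They do not depend on the ultrafilter, so the sequences $E_j^k$ converge. \QED

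\vskip3mm
{\bf 5.3. Fixed points.}
\vskip2mm
{\bf 5.3 Theorem:} Let $B_\beta$ be a boundary condition of a compact unitary CFT, with $g$ and $E$ as in Thm.\ 4.3.

(i) The curve $e^{E\beta}B_\beta$, $\beta\geq1$, is relatively compact in $\HH^\times$. The set $\Lambda$ of its limit points for $\beta\to\infty$ is non-empty, compact and connected.

(ii) Every $B\in\Lambda$ is a conformal boundary condition with $\la\Omega,B\ra=g$.

(iii) If $\mu_k\to\infty$ and $e^{E\mu_k}B_{\mu_k}\to B$, then the rescaled boundary conditions (2.7) satisfy $B^{(\mu_k)}_\beta\to B$ for every $\beta$. Their correlation functions (2.5), and the eigenvalues of $\mu_k(H_{\mu_k\ell}-2E)$, converge to those of $B$.

(iv) The entropy $s$ is constant if and only if $B_\beta=e^{-E\beta}B$ with $B$ conformal.

{\it Proof:} By (4.9), $e^{E\beta}z(\beta)\to g$. Together with Thm.\ 3.2, this shows that the curve is relatively compact. The rest of (i) holds for every relatively compact continuous curve in a metric space.

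Fix $t>1$, and put $\bar b_\beta=\int_\beta^{t\beta}b_{\beta'}\,d\beta'/\beta'$. By Thm.\ 3.2, every sequence $\beta_k\to\infty$ has a subsequence along which
$$b_{\beta_k}\to b,\qquad b_{t\beta_k}\to b',\qquad\bar b_{\beta_k}\to\bar b\qquad\hbox{in }\HH^\times .$$
Integrate (5.1) over $[\beta_k,t\beta_k]$ with the measure $d\beta/\beta$. By (5.2), (4.1) and the Cauchy-Schwarz inequality, the squared $L^2$ norm of the result on $[\frac{3\pi}4,\frac{5\pi}4]$ is at most
$$K_v\,\log t\;\big(s(\beta_k)-s(t\beta_k)\big).$$
This tends to zero {\em because $s$ is bounded below}. Lemma A.1(ii) allows us to pass to the limit term by term, so
\begin{equation}
\la b'-b,X\Omega\ra+\sum_{n\neq0}\frac{e^{-in\varphi}}n\,\la\bar b,(L_n-\bar L_{-n})X\Omega\ra=0\tag{5.5}
\end{equation}
on that interval. By the same lemma, the left side is real analytic in $\varphi$. Thus it vanishes identically, and so do all its Fourier coefficients. This holds for every $v\in V$. Lemma A.1(iii) now gives
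\begin{equation}
b'=b,\qquad(L_{-n}-\bar L_n)\,\bar b=0\quad(n\neq0).\tag{5.6}
\end{equation}

The sequence was arbitrary, so the first equation shows that $b_{t\beta}-b_\beta\to0$ as $\beta\to\infty$. This holds for every $t>1$, hence for every $t>0$. Consequently, if $b_{\mu_k}\to b$, then $b_{\mu_k\beta}\to b$ for all $\beta>0$. By dominated convergence $\bar b_{\mu_k}\to b\log t$, and the second equation in (5.6) gives $(L_n-\bar L_{-n})b=0$ for $n\neq0$. For $n=0$, this is $Sb=0$.

It follows that $B^{(\mu_k)}_\beta\to gb$ for every $\beta$. By Lemma 5.2, $B=gb$ is a boundary condition, and we have just seen that it is conformal. This proves (ii) and (iii).

If $s$ is constant, then $\Cb=0$ and $z(\beta)=ge^{-E\beta}$. By (5.2) and analyticity, $\alpha_\beta=0$, so $\dot b=0$ by Lemma A.1(iii). Thus $e^{E\beta}B_\beta$ is constant, and it is conformal by (ii). The converse in (iv) is clear. \QED

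{\it Remark:} Since $\Lambda$ is connected, the flow converges as soon as one of its limit points is isolated among the conformal boundary conditions with the same $g$. It also converges if the latter form a totally disconnected set.

{\bf 5.4 Theorem:} Fix a compact unitary CFT.

(i) For each $G$, the conformal boundary conditions with $\la\Omega,B\ra\leq G$ form a compact subset of $\HH^\times$.

(ii) If the theory admits any boundary condition, then it admits a conformal one. In this case the infimum of $s(\beta)$, over all boundary conditions and all temperatures, is attained by a conformal boundary condition.

{\it Proof:} (i) The set is bounded by Thm.\ 3.2. If $B$ lies in its closure, then $\la\Omega,B\ra\geq e^{-12c}Z_2^{-1/2}>0$ by Thm.\ 4.3. So $B$ is a boundary condition by Lemma 5.2. It is conformal because the $L_n$ and $\bar L_n$ act continuously on $\HH^\times$.

(ii) By Thm.\ 5.3 and Cor.\ 4.2, for every boundary condition and every $\beta$ there is a conformal boundary condition whose entropy is at most $s(\beta)$. By (i), the continuous function $\la\Omega,B\ra$ attains its minimum among the conformal ones. \QED

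\section{Conclusion}

We have shown that a compact unitary bulk theory confines all its normalized boundary states to a compact set, whose size is controlled by $c$ and one genus two partition function (Sect.\ 3). As a consequence, a boundary can release only a finite amount of entropy when it is cooled from a given temperature to zero (Sect.\ 4). Since the loss of entropy dominates the departure from conformal invariance, every infrared limit is conformal (Sect.\ 5).

A junction of several critical wires, and in particular a line defect, is a boundary of a tensor product theory. The results therefore apply to junctions as well. Under tensor products $c$ is additive and $Z_2$ is multiplicative, so the bound (1.4) is additive over the wires.

Two questions remain open. The first is whether $\Lambda$ is always a single point. The second concerns operators localized at the boundary, on which Def.\ 2.2 imposes nothing. Our fixed points are conformal boundary conditions in the sense of that definition. We have not derived for them the remaining sewing relations of an open-closed CFT, including the existence of a vacuum vector in $\KK_\ell$, nor a net of local algebras as in \cite{LR}.

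\appendix
\section{Estimates on Virasoro representations}

We recall the energy bound \cite{GW}
\begin{equation}
\|L_n\psi\|\leq{\rm const}\,(1+|n|)^{3/2}\,\|(1+D)\psi\|,\tag{A.1}
\end{equation}
which holds also for $\bar L_n$. It implies that these operators act continuously on $\HH^\times$. Part (i) of the following lemma is the familiar contraction property of the M\"obius semigroup.

{\bf A.1 Lemma:} (i) If $0<q\leq1$ and $|a|,|a'|\leq1-q$, then $e^{aL_{-1}+a'\bar L_{-1}}q^D$ is a contraction.

(ii) Let $X=v(-1)$. There is a constant $K'_v$ such that, for all $B\in\HH^\times$ with $SB=0$,
$$|\la B,L_nX\Omega\ra|+|\la B,\bar L_nX\Omega\ra|\leq K'_v\,\|(\tfrac9{10})^DB\|\,(\tfrac23)^{|n|}.$$

(iii) If $B\in\HH^\times$ and $\la B,v(-1)\Omega\ra=0$ for all $v\in V$, then $B=0$.

{\it Proof:} (i) It suffices to treat one chirality, and $q<1$. For $v\in V$, the vector $\psi(t)=\exp\big(a\frac{1-q^t}{1-q}L_{-1}\big)\,q^{tL_0}v$ satisfies
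$$\psi'(t)=|\log q|\,\Big(\frac a{1-q}L_{-1}-L_0\Big)\psi(t)\qquad(0\leq t\leq1).$$
In a positive-energy representation, the translation generator and its rotations are positive. This means ${\rm Re}\la\psi,aL_{-1}\psi\ra\leq|a|\la\psi,L_0\psi\ra$. Hence $\|\psi(1)\|\leq\|\psi(0)\|$.

(ii) Since $e^{-1}<\frac12$, we have $X\Omega=2^{-D}\psi$ with $\psi\in\HH$. As $SB=0$, only the component $\psi_n$ of $\psi$ with $S=n$ contributes to $\la B,L_nX\Omega\ra$. On this component $D\geq|n|$. With $q=\frac9{10}$ and (A.1),
\begin{align*}
|\la B,L_nX\Omega\ra|&\leq\|q^DB\|\;q^{-|n|}\,\|L_n(2q)^{-D}\psi_n\|\\
&\leq{\rm const}\,\|q^DB\|\,(1+|n|)^{5/2}(2q^2)^{-|n|}.
\end{align*}
Now use $2q^2>\frac32$. The argument for $\bar L_n$ is the same.

(iii) By (i), the function $(a,a')\mapsto\la B,e^{aL_{-1}+a'\bar L_{-1}}v\ra$ is holomorphic for $|a|,|a'|<1$. Because $R$ is invertible, the hypothesis says that it vanishes at $a=a'=e^{-1}$ for every $v\in V$. Its derivatives are functions of the same form, so they vanish there too. Hence it vanishes at the origin, that is, $\la B,v\ra=0$ for all $v\in V$. \QED

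\end{document}
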